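\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{defin}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\on}[1]{\operatorname{#1}}

\title[Brauer classes of index $p^2$ and abelian torsors]{Brauer classes of index $p^2$ not split by low-dimensional abelian torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, the generic division algebra of degree $p^2$ and period $p$ is not split by any torsor under a $g$-dimensional abelian variety once the prime $p$ exceeds $(4g)^8$. Thus the dimension needed to split a Brauer class can be as large as a fixed positive power of its index.
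\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field. A smooth integral $F$-variety $T$ \emph{splits} a class $\alpha\in\Br(F)$ if $\alpha_{F(T)}=0$. Clark and Saltman asked whether one can always take $T$ to be a genus one curve. Reichstein and Scavia \cite{RS} showed that one cannot. On the other hand, Ho and Lieblich \cite{HL} proved that some torsor under an abelian variety always splits $\alpha$. This leaves a quantitative problem.

\begin{question}\label{question}
Let $g(n)$ be the least integer such that every Brauer class of index $n$, over every field of characteristic zero, is split by a torsor under an abelian variety of dimension at most $g(n)$. How large is $g(n)$?
\end{question}

The results in the literature which bear most directly on Question~\ref{question} are these.
\begin{itemize}
\item Genus one curves suffice for classes of index at most $5$, by de Jong and Ho \cite{dJH}, and for all classes over number fields, by Antieau, Auel and Scavia \cite{AAS}.
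\item They suffice for cyclic classes over fields containing $\overline{\Q}$, by Antieau and Auel \cite[Theorem C]{AA}.
\item By \cite[Theorem 1.2]{RS}, the sum of $r$ generic symbols of prime degree $p$ over an iterated Laurent series field is not split by a torsor of dimension $g$ if $r\geqslant 5g^2+2g$ (for $p$ odd) or $r\geqslant 9g^2+2g-1$ (for $p=2$). Ofek, Reichstein and Scavia \cite{ORS} extended this, with the same bounds, to torsors under other algebraic groups.
\end{itemize}
The classes of \cite{RS} have index $n=p^r$, and the resulting lower bound on $g(n)$ is of order $\sqrt r$, whatever $p$ may be. If the ground field is algebraically closed, these classes are split by a product of $r$ genus one curves. So no analysis of them can give a lower bound larger than $\log_2 n$.

We show that, for a different class, $r=2$ is enough for every $g$, with $p$ polynomial in $g$. Let $k$ be a field of characteristic zero, let $m\mid n$, and let $V$ be a generically free representation of $\bG=\mathrm{GL}_n/\mu_m$ over $k$. The generic $\bG$-torsor over $F_{n,m}\coloneqq k(V)^{\bG}$ defines the \emph{generic algebra} of degree $n$ and period dividing $m$. We write $\alpha_{n,m}\in\Br(F_{n,m})$ for its class. In particular, $\alpha_{p^2,p}$ has index $p^2$ and period $p$. Up to purely transcendental extensions, $\alpha_{n,n}$ is the class of the universal division algebra of degree $n$.

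\begin{thm}\label{mainthm}
Let $k$ be a field of characteristic zero, let $g\geqslant1$, and let $p>(4g)^8$ be a prime. Suppose that $p\mid m\mid n$ and $p^2\mid n$. Then $\alpha_{n,m}$ is not split by any torsor under a $g$-dimensional abelian variety, either over $F_{n,m}$ or over a finite extension of $F_{n,m}$ of degree prime to $p$.
\end{thm}

\begin{cor}\label{maincor}
\begin{enumerate}
\item If $p$ is a prime and $p^2\mid n$, then $g(n)\geqslant\frac14p^{1/8}$. In particular, $g(n)\geqslant\frac14n^{1/16}$ when $n=p^2$.
\item For each $g$, only finitely many prime powers $n=p^r$ with $r\geqslant2$ satisfy $g(n)\leqslant g$.
\end{enumerate}
\end{cor}

Part (1) is immediate from the theorem, and (2) follows by applying \cite{RS} to the finitely many primes $p\leqslant(4g)^8$.

Theorem~\ref{mainthm} is best possible in two respects. First, $p^2\mid n$ cannot be weakened to $p\mid n$. Indeed, after a suitable prime-to-$p$ extension a class of index $p$ becomes cyclic and is split by a genus one curve; see the introduction of \cite{AAS}. Second, $g(n)$ grows at most polynomially; see Remark~\ref{rmk:upper}. We do not claim that the exponent $8$ is optimal. Our argument says nothing about positive characteristic, and it does not decide whether $g(p^r)$ grows exponentially in $r$ for a fixed prime $p$.

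Here is an outline of the proof. As in \cite{RS}, a torsor splitting $\alpha$ provides a Galois splitting field whose group has rank bounded in terms of $g$. We study this field by topology rather than by valuations. Take $k=\CC$ and spread $\alpha$ out over a smooth variety $X$. Its class in $H^3(X,\Z)$ determines an element $y(\alpha)$ of the connective Morava $K$-theory $k(1)^*(X)$, which is a module over $\F_p[v]$. If $\alpha$ is split by a $g$-dimensional torsor, we prove that
\begin{equation}\label{eq:intro}
v^j\,y(\alpha)^\nu\in v^{j+1}k(1)^*(X)\qquad\text{for some } j<\nu<(4g)^8.
\end{equation}
To do so, we cover a modification of $X$ by $O(g^2)$ open sets. On each component of these sets, $\alpha$ is pulled back from the classifying space of a finite $p$-group of class at most two and small rank (Sections~\ref{sec:quotients} and \ref{sec:torsors}). Such groups are treated in Section~\ref{sec:groups}, and the local conclusions are glued by a lemma from Section~\ref{sec:morava}. For the generic algebra, however, \eqref{eq:intro} fails whenever $j<\nu<p$ (Section~\ref{sec:generic}).

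Several ingredients have antecedents. The study of Brauer classes through the topology of classifying spaces follows Antieau and Williams \cite{AW}. The class $y$ comes from Tamanoi \cite{Tamanoi}, and its reduction was studied on $B\mathrm{PGL}_n$ by Gu \cite{Gu}. The nilpotence arguments and the use of flag varieties go back to Quillen \cite{Quillen}. Lemma~\ref{lem:manifold} is a quantitative special case of the Tate vanishing theorem of Greenlees and Sadofsky \cite{GS}. Lemma~\ref{lem:theta} is a form of the theta group description of the period-index obstruction; cf.\ O'Neil \cite{ONeil}.

\section{Divisibility in connective Morava \texorpdfstring{$K$}{K}-theory}\label{sec:morava}

From now on $p\geqslant5$ is a prime. Spaces have the homotopy type of CW complexes, and complex varieties carry the analytic topology. Cohomology has coefficients in $\F_p$ unless others are indicated. We write $Y_{hG}$ for the Borel construction of a $G$-space $Y$.

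Let $h=k(1)$ be connective Morava $K$-theory at $p$. It is a graded commutative, complex oriented theory with coefficient ring $\F_p[v]$, where $\deg v=-2(p-1)$, and with $p$-series $[p](x)=vx^p$. We use the following standard facts.
\begin{itemize}
\item The reduction map $h^*(X)\to H^*(X)$, $z\mapsto\bar z$, is multiplicative and has kernel $v\,h^*(X)$.
\item The periodic theory $K(1)=h[v^{-1}]$ has a ring map to $KU/p$. For $i\leqslant0$ we have $h^i(X)=K(1)^i(X)$. In particular $h^{-2j(p-1)}(X)=v^jh^0(X)$ for $j\geqslant0$.
\item If $X$ is connected, an element of $h^0(X)$ with non-zero restriction to a point is a unit.
\end{itemize}

Let $\iota\in H^3(K(\Z,3))$ be the fundamental class and $Q_2$ the Milnor operation. By \cite{Tamanoi}, $Q_2\iota$ lifts to Brown--Peterson cohomology, and hence to $h$. Fix a lift
\[y\in h^{2p^2+2}(K(\Z,3)),\qquad \bar y=Q_2\iota.\]
For $\beta\in H^3(X,\Z)$, let $y(\beta)\in h^{2p^2+2}(X)$ be the pullback of $y$ along $\beta$.

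\begin{defin}
Let $z\in h^*(X)$ be homogeneous of even degree. The \emph{defect} $\delta(z)$ is the least $j\geqslant0$ for which there are homogeneous elements $a_0,a_1,\ldots\in h^*(X)$ with
\[a_0=v^j,\qquad za_l=va_{l+1}\quad(l\geqslant0).\]
It is $\infty$ if there is no such $j$.
\end{defin}

Equivalently, $\delta(z)\leqslant j$ if and only if $v^j$ lies in a graded subgroup $I\subset h^*(X)$ with $zI\subset vI$. We have $\delta(z)=0$ exactly when $\bar z=0$. The defect does not increase under pullback or when $z$ is replaced by a positive power. On a disjoint union it is the supremum of the defects on the pieces. Finally,
\begin{equation}\label{eq:defect}
\delta(z)\leqslant j\quad\Longrightarrow\quad v^jz^{j+1}\in v^{j+1}h^*(X).
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\pi\colon Y\to X$ be a map with $X$ connected, equipped with a Gysin homomorphism $\pi_!\colon h^*(Y)\to h^*(X)$ satisfying the projection formula. Suppose that, for some homogeneous $c\in h^*(Y)$, the restriction of $\pi_!(c)$ to a point lies in $\F_p^\times v^i$. Then $\delta(z)\leqslant\delta(\pi^*z)+i$ for all $z$.
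\end{lemma}

\begin{proof}
We have $\pi_!(c)=v^iu$ for a unit $u\in h^0(X)$. If $(a_l)$ is a sequence for $\pi^*z$ starting with $v^j$, then $(u^{-1}\pi_!(ca_l))$ is a sequence for $z$ starting with $v^{i+j}$.
\end{proof}

\begin{lemma}\label{lem:glue}
Suppose that $X$ is the union of $s$ open sets, on each of which $z$ has defect at most $j$. Then $\delta(z)\leqslant s(2j+2)$.
\end{lemma}

\begin{proof}
By induction it is enough to treat $X=U\cup V$, with $\delta(z|_U)\leqslant i$ and $\delta(z|_V)\leqslant j$, and to show that $\delta(z)\leqslant i+2j+2$. Choose sequences $(a_l)$ on $U$ and $(b_l)$ on $V$ with $a_0=v^i$ and $b_0=v^j$. On $U\cap V$ we have
\[va_{l+1}b_{l'}=za_lb_{l'}=va_lb_{l'+1}.\]
Hence $va_lb_0=va_0b_l$, that is, $v^{j+1}a_l=v^{i+1}b_l$. By Mayer--Vietoris, there are $c_l\in h^*(X)$ restricting to $v^{j+1}a_l$ on $U$ and to $v^{i+1}b_l$ on $V$. We take $c_0=v^{i+j+1}$.

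The class $zc_l-vc_{l+1}$ vanishes on $U$ and on $V$. So it equals $\partial e_l$ for some $e_l\in h^*(U\cap V)$, where $\partial$ is the connecting map. Let $I$ be the subgroup generated by the classes $v^{j+1}c_l$ and $\partial(b_le)$, for $l\geqslant0$ and homogeneous $e\in h^*(U\cap V)$. Then
\[z\,v^{j+1}c_l=v\bigl(v^{j+1}c_{l+1}+\partial(b_0e_l)\bigr),\qquad z\,\partial(b_le)=v\,\partial(b_{l+1}e).\]
Thus $zI\subset vI$, and $I$ contains $v^{j+1}c_0=v^{i+2j+2}$.
\end{proof}

\section{Finite \texorpdfstring{$p$}{p}-groups of class two}\label{sec:groups}

\begin{defin}
A finite $p$-group $G$ has \emph{type $(d,f)$} if every subgroup of $G$ is generated by $d$ elements, $[G,G]$ is central and generated by $f$ elements, and there is an abelian subgroup $B\supset[G,G]$ such that $G/B$ is generated by $f$ elements.
\end{defin}

This property passes to subgroups and quotients. The goal of this section is the following bound, which does not involve the order of $G$.

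\begin{prop}\label{prop:groups}
Let $G$ have type $(d,f)$, and set
\[j=5f^2+2d,\qquad \nu=(d+1)(2f^2+f+1).\]
If $j\leqslant p$, then $\delta(y(\beta)^\nu)\leqslant j$ for every $\beta\in H^3(BG,\Z)$.
\end{prop}

Fix $G$ and $B$. Since $p$ is odd, Baer's formula $x+x'\coloneqq xx'[x,x']^{-1/2}$ makes the set $G$ into an abelian group, in which $px=x^p$ and the commutator is bilinear. In particular,
\[\Omega=\{x: x^p=1\}\qquad\text{and}\qquad G^p=\{x^p:x\in G\}\]
are normal subgroups. We will also use the following fact of linear algebra. Any alternating bilinear form $\omega\colon G\times G\to\F_p$ which vanishes on $B\times B$ can be written as
\begin{equation}\label{eq:forms}
\omega=\sum_{l=1}^f\varphi_l\wedge\psi_l,\qquad\varphi_l,\psi_l\in\on{Hom}(G,\F_p).
\end{equation}
Here one takes the $\varphi_l$ to span $\on{Hom}(G/B,\F_p)$.

\begin{lemma}\label{lem:inflation}
For every $\beta\in H^3(BG,\Z)$, the restriction of $\beta$ to $\Omega$ is inflated from $\Omega/(\Omega\cap G^p)$.
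\end{lemma}

\begin{proof}
View $\beta\in H^2(G,\CC^\times)$ as a central extension $\tilde G$ of $G$ by $\CC^\times$. It has class at most three, and its triple commutators define a trilinear map $G^3\to\CC^\times$. Let $x,w\in\tilde G$, with $w$ lying over $\Omega$. Every triple commutator involving $w$ is killed by $p$, hence by $\binom p2$. Therefore
\[[x^p,w]=[x,w]^p=[x,w^p]=1.\]
So the preimage of $\Omega\cap G^p$ is central in the preimage $\tilde\Omega$ of $\Omega$. As $\CC^\times$ is divisible, it has a complement in this abelian group. The quotient of $\tilde\Omega$ by the complement is an extension of $\Omega/(\Omega\cap G^p)$ whose inflation is $\tilde\Omega$.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
Let $Y$ be a $G$-space. If $z\in H^*(Y_{hG})$ vanishes on $Y_{h\Omega}$, then $z^\nu=0$.
\end{lemma}

\begin{proof}
We will apply the following claim twice.

\begin{claim}\label{claim:spheres}
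Let $P\subset G$ be a subgroup, let $\chi_1,\dots,\chi_a\colon P\to\CC^\times$ be characters with $c_1(\chi_i)^b=0$ in $H^*(BP)$, and let $P'$ be their common kernel. If $z\in H^*(Y_{hP})$ vanishes on $Y_{hP'}$, then $z^{a(2b-1)+1}=0$.
\end{claim}

\begin{proof}
Let $\Sigma$ be the product of the unit spheres of the representations $\chi_i^{\oplus b}$. Their Euler classes vanish, so $H^*(Y_{hP})\to H^*((Y\times\Sigma)_{hP})$ is injective by the Gysin sequence. The group $P/P'$ acts freely on $\Sigma$. The quotient manifold is the union of $\dim\Sigma+1=a(2b-1)+1$ open sets over which this covering is trivial. Over each of them the projection to $Y_{hP}$ factors through $Y_{hP'}$, so $z$ vanishes there. The claim follows by taking relative cup products.
\end{proof}

Let $G'=\{x:x^p\in[G,G]\}$. For $x,x'\in G'$ we have $[x,x']^p=[x^p,x']=1$. So $x\mapsto x^p$ is a homomorphism $G'\to[G,G]$, with kernel $\Omega$. Hence $\Omega$ is the common kernel of $f$ characters of $G'$ of the form $\chi(x)=\theta(x^p)$, where $\theta$ is a character of $[G,G]$.

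Extend $\theta$ to a character $\theta'$ of $(G,+)$. On $G'$ we have
\[\theta'(x)^p=\chi(x),\qquad \theta'(xx')=\theta'(x)\,\theta'(x')\,\theta([x,x']^{1/2}).\]
Thus $c_1(\chi)\in H^2(BG')$ is represented, up to sign, by the alternating form $\theta([x,x']^{1/2})$, with values in $\mu_p\cong\F_p$. By \eqref{eq:forms} for $G'$, it is a sum of $f$ products of two classes of degree one. So $c_1(\chi)^{f+1}=0$. By Claim~\ref{claim:spheres}, $z^{2f^2+f+1}$ vanishes on $Y_{hG'}$.

Finally, $G'$ is the common kernel of the $p$th powers of $d$ characters generating $\on{Hom}(G,\CC^\times)$. These powers have $c_1=0$ in $H^2(BG)$. We conclude by Claim~\ref{claim:spheres} with $a=d$ and $b=1$.
\end{proof}

\begin{lemma}\label{lem:manifold}
Let $\bar G=G/G^p$. There exist a closed stably complex manifold $M$ of dimension at most $2j(p-1)$, a principal $\bar G$-bundle $q\colon Y\to M$, and a homogeneous class $c\in h^*(M)$ such that $\int_Yq^*c=v^j$.
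\end{lemma}

\begin{proof}
By Baer's formula and \eqref{eq:forms}, we may write $\bar G=V\times\F_p^{f'}$. Here $V$ is an $\F_p$-vector space of dimension at most $d$, $f'\leqslant f$, and the group law is twisted by a cocycle with components $\frac12\sum_{l=1}^f\varphi_{il}\wedge\psi_{il}$ for $1\leqslant i\leqslant f'$. Let $\Gamma=V\times\F_p^{f'f}$, with the law twisted by the cocycle with components $\frac12\varphi_{il}\wedge\psi_{il}$. Summing over $l$ gives a surjection $\Gamma\to\bar G$. Each pair $(i,l)$ gives a homomorphism
\[\Gamma\to\mathbb H,\qquad (u,t)\mapsto(\varphi_{il}(u),\psi_{il}(u),t_{il}),\]
to the Heisenberg group $\mathbb H$ of order $p^3$ and exponent $p$.

Let $\rho$ be an irreducible representation of $\mathbb H$ of dimension $p$. Its $K$-theoretic Euler class $\lambda_{-1}(\rho)\in R(\mathbb H)$ has character $\det(1-\rho(x))$. This is $0$ if $x$ is not central, and is $(1-\zeta)^p$ with $\zeta\in\mu_p$ if $x$ is central. All these values are divisible by $p$. So the character of $\lambda_{-1}(\rho)^4$ is divisible by $p\,|\mathbb H|$, and the orthogonality relations give $\lambda_{-1}(\rho^{\oplus4})\in pR(\mathbb H)$. Likewise $\lambda_{-1}(\chi^{\oplus p})=(1-\chi)^p\in pR(V)$ for every character $\chi$ of $V$.

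Let $\Sigma$ be the product of the unit spheres of the following representations of $\Gamma$: the $f'f$ pullbacks of $\rho^{\oplus4}$, and the $\chi^{\oplus p}$ for $\chi$ in a basis of the character group of $V$. Every non-trivial element of $\Gamma$ acts by a non-trivial scalar on one of the factors, so $\Gamma$ acts freely. Put $M=\Sigma/\Gamma$ and $Y=\Sigma/\on{Ker}(\Gamma\to\bar G)$. The manifold $M$ is stably complex, and
\[\dim M\leqslant f^2(8p-1)+d(2p-1)\leqslant 2j(p-1).\]

By Atiyah's theorem \cite{Atiyah}, $(KU/p)^0(B\Gamma)=R(\Gamma)/p$. By the Gysin sequence, this group injects into $(KU/p)^0(M)$. The transfer $q_!(1)$ is the image of the regular representation of $\bar G$. This is non-zero in $R(\Gamma)/p$, since it contains the trivial representation once. Hence $q_!(1)\neq0$ in $K(1)^0(M)$ as well.

Poincar\'e duality over the graded field $\F_p[v^{\pm1}]$ now yields a homogeneous $c\in K(1)^*(M)$ with
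\[\int_Yq^*c=\int_Mc\cdot q_!(1)=v^j.\]
Its degree is $\dim M-2j(p-1)\leqslant0$, so $c\in h^*(M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:groups}]
Let $G$ act through $\bar G$ on the manifold $Y$ of Lemma~\ref{lem:manifold}, and let $\pi\colon Y_{hG}\to BG$ be the projection. The group $\bar\Omega=\Omega/(\Omega\cap G^p)$ acts freely on $Y$. By Lemma~\ref{lem:inflation}, the restriction of $\pi^*\bar y(\beta)$ to $Y_{h\Omega}$ is pulled back from $Y_{h\bar\Omega}\simeq Y/\bar\Omega$. This is a manifold of dimension at most $2p(p-1)<2p^2+2$, so the restriction is zero. By Lemma~\ref{lem:nilpotent}, $\pi^*y(\beta)^\nu$ has defect $0$.

The vertical tangent bundle of $\pi$ is pulled back from $M$, so it is stably complex and $\pi$ has a Gysin map. Lemma~\ref{lem:transfer}, applied to the pullback of $c$ along $Y_{hG}\to M$, completes the proof.
\end{proof}

\section{Quotients by finite group actions}\label{sec:quotients}

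The Galois covers that we will meet are ramified. The next proposition replaces a ramified cover by unramified covers of a few open sets. Their number depends only on the ranks of the stabilizers, and not on their orders.

\begin{prop}\label{prop:cover}
Let a finite $p$-group $G$ act smoothly on a manifold $Z$. Suppose that each stabilizer $G_z$ is abelian and generated by $d$ elements, and that each character of $G_z$ is the fiber at $z$ of a $G$-equivariant complex line bundle on $Z$. Let $\alpha\in H^3(Z/G,\Z)$ and $\beta\in H^3(BG,\Z)$ have the same pullback to $Z_{hG}$. Then for every $s\geqslant1$ there are $G$-invariant open sets $Z_1,\dots,Z_s\subset Z$ with the following properties.
\begin{enumerate}
\item Each point of $Z$ lies in all but at most $d$ of the $Z_i$.
\item Let $W$ be a connected component of a $G$-invariant open subset of some $Z_i$, and let $P\subset G$ be the stabilizer of $W$. Then the restriction of $\alpha$ to the open set $W/P\subset Z/G$ is pulled back from $H^3(B(P/N),\Z)$, for some normal subgroup $N\subset P$ and some map $W/P\to B(P/N)$.
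\end{enumerate}
\end{prop}

\begin{proof}
Choose an equivariant triangulation of $Z$ \cite{Illman} and subdivide it barycentrically twice. The stabilizers of the vertices of any simplex are then totally ordered by inclusion, and the stabilizer of an interior point is the smallest of them. Let $t_w(z)$ be the barycentric coordinate of $z$ at the vertex $w$. For a real number $\lambda$, put
\[N_\lambda(z)=\prod_{t_w(z)>0}G_w^{\,p^{e_w}},\qquad e_w=\max\bigl(0,\lceil-\log t_w(z)-\lambda\rceil\bigr).\]
This is a subgroup of the largest of the abelian groups $G_w$ which occur. It depends equivariantly on $z$ and increases with $\lambda$. Since $N_{\lambda+1}(z)^p\subset N_\lambda(z)$, we have
\begin{equation}\label{eq:index}
[N_{\lambda+1}(z):N_\lambda(z)]\leqslant p^d.
\end{equation}
Let $\lambda_0=\log(\dim Z+1)$. For $\lambda\geqslant\lambda_0$, the vertex with the largest coordinate has $e_w=0$, and so $G_z\subset N_\lambda(z)$.

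Put $\lambda_i=\lambda_0+i/s$, and let $\lambda_i'$ be the midpoint of $[\lambda_{i-1},\lambda_i]$. Define $Z_i$ to be the set of points near which the function $N_{\lambda_i'}$ is constant.

\smallskip
(1) If $z'$ is close enough to $z$, then
\[N_{\lambda_{i-1}}(z)\subset N_{\lambda_i'}(z')\subset N_{\lambda_i}(z).\]
Indeed, if $t_w(z)>0$ then $\log t_w$ changes by less than $1/(2s)$. If $t_w(z)=0$, then $t_w(z')$ is so small that $w$ contributes the trivial group. Thus $z\in Z_i$ whenever $N_{\lambda_{i-1}}(z)=N_{\lambda_i}(z)$. By \eqref{eq:index}, this equality fails for at most $d$ values of $i$.

\smallskip
(2) The function $N_{\lambda_i'}$ is constant on $W$. Let $N$ be the intersection of its value with $P$. Then $N$ is normal in $P$ and contains the stabilizer of every point of $W$. Therefore $W/N\to V\coloneqq W/P$ is a connected Galois covering with group $P/N$. It is classified by a map $\varphi\colon V\to B(P/N)$ which is surjective on fundamental groups. The fibration $\mathcal V\coloneqq(W/N)_{hP}\to V$ has fiber $BN$, and is the pullback of $BP\to B(P/N)$ along $\varphi$.

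For every $z\in W$, some vertex $w$ with $t_w(z)>0$ is fixed by $N$. Discarding the coordinates at the vertices not fixed by $N$, and rescaling the others, defines a $P$-equivariant map $r\colon W\to Z^N$. It is equivariantly homotopic in $Z$ to the inclusion, and it factors through $W/N$. So it induces a map $\mathcal V\to Z_{hG}$, whose composite with $Z_{hG}\to Z/G$ is homotopic to $\mathcal V\to V\subset Z/G$. Pulling back along this map, we find:
\begin{enumerate}
\item[(a)] $\alpha|_V$ and $\beta|_P$ have the same pullback to $\mathcal V$;
\item[(b)] $H^2(\mathcal V,\Z)\to H^2(BN,\Z)=\on{Hom}(N,\CC^\times)$ is onto, by the hypothesis on line bundles.
\end{enumerate}

Compare the integral Serre spectral sequences of $BP\to B(P/N)$ and $\mathcal V\to V$. Their rows $E^{*,1}$ vanish, and $E_\infty^{0,3}\subset E_2^{0,3}$, $E_\infty^{1,2}\subset E_2^{1,2}$. The comparison map is injective on these two $E_2$-terms, because $\varphi$ is surjective on fundamental groups. By (a), the components of $\beta|_P$ in $E_\infty^{0,3}$ and $E_\infty^{1,2}$ therefore vanish. Hence $\beta|_P$ is inflated from a class $\beta'\in H^3(B(P/N),\Z)$.

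By (b), the differential $d_3\colon E_3^{0,2}\to E_3^{3,0}$ for $\mathcal V\to V$ is zero. So $H^3(V,\Z)\to H^3(\mathcal V,\Z)$ is injective, and (a) gives $\alpha|_V=\varphi^*\beta'$.
\end{proof}

\section{Classes split by torsors under abelian varieties}\label{sec:torsors}

For a field $F$, let $\Gamma_F=\on{Gal}(\bar F/F)$. For a finite abelian group $\Phi$, let $\widehat\Phi=\on{Hom}(\Phi,\CC^\times)$.

\begin{lemma}\label{lem:theta}
Let $F\supset\CC$, and let $\alpha\in\Br(F)$ be a class of $p$-power order which is split by a torsor $T$ under an abelian variety $A$. Then there are a $\Gamma_F$-stable finite $p$-subgroup $\Phi\subset A(\bar F)$ and a continuous homomorphism $\Gamma_F\to\widehat\Phi\rtimes\on{Aut}(\Phi)$, lifting the action on $\Phi$, such that $\alpha$ comes from $H^2(G,\CC^\times)$, where $G$ is the image of this homomorphism.
\end{lemma}

\begin{proof}
The sequence $\on{Pic}(T_{\bar F})^{\Gamma_F}\to\Br(F)\to\Br(T)$ is exact. So $\pm\alpha$ is the obstruction to descending a line bundle $\mathcal L$ with Galois-invariant class. Twisting by a high power of an ample line bundle on $T$, we may assume that $\mathcal L$ is ample. Let $V=H^0(T_{\bar F},\mathcal L)$. Then $\Gamma_F$ acts semilinearly on $\on{End}(V)$, and for the appropriate choice of sign the algebra of invariants has class $\alpha$.

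Each point $x$ of the finite group $K(\mathcal L)=\{x\in A(\bar F):t_x^*\mathcal L\cong\mathcal L\}$ acts on $V$ up to scalars, and so defines a line $E_x\subset\on{End}(V)$. We have $\sigma E_x=E_{\sigma x}$ for $\sigma\in\Gamma_F$. By \cite[\S1]{Mumford}, this projective representation is irreducible, its commutator pairing $\langle\ ,\ \rangle$ is non-degenerate, and $|K(\mathcal L)|=(\dim V)^2$. Hence $\on{End}(V)=\bigoplus_xE_x$.

Let $\Phi$ be the $p$-primary part of $K(\mathcal L)$. Then $\on{End}(V)$ is the tensor product of the $\Gamma_F$-stable matrix algebra $\mathcal E=\bigoplus_{x\in\Phi}E_x$ and a $\Gamma_F$-stable matrix algebra of degree prime to $p$. Thus $\mathcal E^{\Gamma_F}$ has class $\alpha$.

A class in $H^2(\Phi,\bar F^\times)$ is determined by its commutator pairing. Since $p$ is odd, we may choose bases $u_x\in E_x$ with $u_xu_{x'}=\langle x,x'/2\rangle u_{x+x'}$. These structure constants lie in $\CC$ and are invariant under the action of $\Gamma_F$ on $\Phi$. It follows that $\sigma u_x=\chi_\sigma(\sigma x)u_{\sigma x}$ with $\chi_\sigma\in\widehat\Phi$. So $\Gamma_F$ acts on the complex matrix algebra $\mathcal E_0=\bigoplus\CC u_x$ through a subgroup $G\subset\widehat\Phi\rtimes\on{Aut}(\Phi)$, and $\mathcal E^{\Gamma_F}$ is the corresponding twist of $\mathcal E_0$. Therefore $\alpha$ comes from the class in $H^2(G,\CC^\times)$ of the projective representation $G\to\on{Aut}(\mathcal E_0)$.
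\end{proof}

For a smooth complex variety $X$ and $\alpha\in\Br(X)$, we also write $\alpha$ for its topological class in $H^3(X,\Z)$.

\begin{prop}\label{prop:obstruction}
Let $p>(4g)^8$, let $X$ be a smooth connected quasi-projective complex variety, and let $\alpha\in\Br(X)$ have $p$-power order. Suppose that, over a finite extension $F/\CC(X)$ of degree prime to $p$, the class $\alpha$ is split by a torsor under a $g$-dimensional abelian variety $A$. Then
\[\delta\bigl(y(\alpha)^{44g^4}\bigr)\leqslant324g^4.\]
\end{prop}

\begin{proof}
Put $e=g(g+1)/2$, $f=2g$ and $d=e+f$.

Choose an odd prime $\ell$ which is a primitive root modulo $p$. As $2g<p-1$, the order of $\mathrm{GL}_{2g}(\F_\ell)$ is prime to $p$. So we may enlarge $F$ and assume that $A[\ell]$ is constant. Polarized abelian varieties with level $\ell$ structure have fine moduli spaces of dimension $e$ \cite[Theorem 7.9]{GIT}. Hence $A$ descends to a finitely generated subfield $\CC\subset F_0\subset F$ of transcendence degree at most $e$. Choose a smooth projective model $S$ of $F_0$ and a simple normal crossing divisor $D\subset S$, such that $A$ comes from an abelian scheme over $S\setminus D$ with constant $\ell$-torsion.

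Let $\Phi$ and $G=\on{Gal}(L/F)$ be given by Lemma~\ref{lem:theta}, and let $\beta\in H^2(G,\CC^\times)=H^3(BG,\Z)$ map to $\alpha_F$. Replacing $F$ by the fixed field of a Sylow subgroup, we may assume that $G$ is a $p$-group. Normalize in $L$ the closure of the image of $\on{Spec}F\to X\times S$, and resolve singularities equivariantly. We obtain a smooth quasi-projective $G$-variety $\tilde X$ with function field $L$, a proper $G$-invariant morphism $\tilde X\to X$, and a $G$-invariant morphism $\tilde X\to S$.

Cover $S$ by coordinate polydiscs $\Delta$ in which $D$ is a union of coordinate hyperplanes.

\begin{claim}\label{claim:local}
The stabilizer $P\subset G$ of a connected component of the preimage of $\Delta$ in $\tilde X$ has type $(d,f)$.
\end{claim}

\begin{proof}
The group $\pi_1(\Delta\setminus D)$ is free abelian on at most $e$ loops. They act on the first integral homology of a fiber of the abelian scheme by commuting operators $1+N_i$. Since the $\ell$-torsion is constant, the abelian scheme has semistable reduction at every divisorial valuation, and each corresponding monodromy operator $\gamma$ satisfies $(\gamma-1)^2=0$ \cite[Expos\'e IX, 3.5 and 4.7]{SGA}. Apply this to the components of $D$ and to the blow-ups of their pairwise intersections. We get $N_i^2=0$, and
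\[2N_iN_{i'}=\bigl((1+N_i)(1+N_{i'})-1\bigr)^2=0.\]
Hence $(\gamma-1)(\gamma'-1)=0$ for all $\gamma,\gamma'\in\pi_1(\Delta\setminus D)$.

Remove from the given component the preimage of $D$ and the points with non-trivial stabilizer. What remains is a connected manifold $W$, so $\pi_1(W/P)\to P$ is onto. The action of $\pi_1(W/P)$ on the torsion of $A$ factors through $\pi_1(\Delta\setminus D)$. Thus the image $\Lambda$ of $P$ in $\on{Aut}(\Phi)$ is abelian and generated by $e$ elements. Moreover, $(\gamma-1)(\gamma'-1)=0$ on $\Phi$, and hence on $\widehat\Phi$, for all $\gamma,\gamma'\in\Lambda$.

The commutator subgroup of $\widehat\Phi\rtimes\Lambda$ therefore lies in the central subgroup $\widehat\Phi^\Lambda$. The group $\widehat\Phi$ is generated by $f$ elements. Taking $B=\widehat\Phi^\Lambda\times\Lambda$, we see that $\widehat\Phi\rtimes\Lambda$ has type $(d,f)$. So does its subgroup $P$.
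\end{proof}

Let $Z$ be the product of $\tilde X$ with the variety of complete flags in a faithful representation of $G$. We check the hypotheses of Proposition~\ref{prop:cover}. The stabilizer of a flag is abelian, and its characters are generated by the fibers of the tautological line bundles. By Claim~\ref{claim:local}, each $G_z$ is generated by $d$ elements.

To compare $\alpha$ and $\beta$, let $U$ be an invariant open subset of a representation of $G$, with free action and with complement of codimension at least $3$. On the smooth variety $(\tilde X\times U)/G$, the Brauer classes defined by $\alpha$ and $\beta$ agree at the generic point. Hence they are equal, and so are their topological classes in $H^3((\tilde X\times U)/G,\Z)=H^3(\tilde X_{hG},\Z)$. Thus $\alpha$ and $\beta$ agree on $Z_{hG}$.

Let $s=d+2e+1$, and let $Z_1,\dots,Z_s$ be given by Proposition~\ref{prop:cover}. The space $S$ has covering dimension at most $2e$. By Ostrand's theorem \cite[Theorem 1]{Ostrand}, there are open sets $S_1,\dots,S_s\subset S$, any $2e+1$ of which cover $S$, such that each $S_i$ is a disjoint union of open subsets of our polydiscs. Let $Z_i'$ be the intersection of $Z_i$ with the preimage of $S_i$. A point of $Z$ misses at most $d+2e$ of the $Z_i'$. So the $s$ open sets $Z_i'/G$ cover $Z/G$.

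A connected component of $Z_i'$ lies over a single polydisc, so its stabilizer has type $(d,f)$ by Claim~\ref{claim:local}. By Proposition~\ref{prop:cover}(2), on each component of $Z_i'/G$ the class $\alpha$ is pulled back from the classifying space of a group of type $(d,f)$. We have $e\leqslant g^2$ and $d\leqslant3g^2$. Hence $s\leqslant6g^2$, and the numbers in Proposition~\ref{prop:groups} satisfy $j\leqslant26g^2<p$ and $\nu\leqslant44g^4$. By Proposition~\ref{prop:groups} and Lemma~\ref{lem:glue}, the defect of $y(\alpha)^{44g^4}$ on $Z/G$ is at most
\[s(2j+2)\leqslant6g^2\cdot54g^2=324g^4.\]

It remains to descend to $X$. By Hilbert's Theorem 90, the generic fiber of $Z/G\to\tilde X/G$ is the flag variety of an $F$-vector space, so it has an $F$-point. Let $X'$ be a resolution of the closure of this point in $Z/G$. The same bound on the defect holds on $X'$. The morphism $\pi\colon X'\to X$ is a proper map of complex manifolds, generically finite of degree $[F:\CC(X)]$. So $\pi_!(1)$ restricts to a non-zero element of $\F_p$ at a general point. We conclude by Lemma~\ref{lem:transfer} with $c=1$.
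\end{proof}

\section{The class \texorpdfstring{$y$}{y} of the generic algebra}\label{sec:generic}

In this section $n=p^2$ and $\mathcal G=U(n)/\mu_p$. Let $\alpha\in H^3(B\mathcal G,\Z)$ be the pullback of the class of the central extension $U(n)\to PU(n)$. Equivalently, $\alpha$ is the class of the extension
\[1\longrightarrow U(1)\xrightarrow{\,z\mapsto(z,z^p)\,}U(n)\times U(1)\longrightarrow\mathcal G\longrightarrow1.\]
It is killed by $p$.

\begin{prop}\label{prop:generic}
Let $0\leqslant j\leqslant p-2$ and $1\leqslant\nu\leqslant p-1$, and let $E=h/v^{j+1}$ be the cofiber of multiplication by $v^{j+1}$. Then $v^jy(\alpha)^\nu$ has non-zero image in $E^*(B\mathcal G)$.
\end{prop}

\begin{proof}
The homotopy fiber of $\alpha\colon B\mathcal G\to K(\Z,3)$ is $X_0=BU(n)\times BU(1)$. The map $X_0\to B\mathcal G$ is a principal $BU(1)$-bundle, on which a line bundle $L$ acts by $(V,L')\mapsto(V\otimes L,L'\otimes L^{\otimes p})$. Its fiber powers $X_s=X_0\times BU(1)^s$ form a simplicial space with realization $B\mathcal G$. We obtain a spectral sequence
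\begin{equation}\label{eq:ss}
E_1^{s,t}=E^t(X_s)\Longrightarrow E^{s+t}(B\mathcal G),
\end{equation}
which converges because $E$ has finitely many non-zero homotopy groups. Put $R=\F_p[v]/(v^{j+1})$. Then
\[E^*(X_s)=R[c_1,\dots,c_n,u,x_1,\dots,x_s],\]
where $c_i=c_i(V)$, $u=c_1(L')$, and the $x_i$ are the first Chern classes on the last $s$ factors.

We first locate $y$. In the analogous spectral sequence for $H^*(K(\Z,3))$, with simplicial space $BU(1)^s$, the $E_2$-term is the cohomology of the additive formal group. It is the tensor product of an exterior algebra on the classes $x_1^{p^i}\in E_2^{1,2p^i}$, for $i\geqslant0$, and a polynomial algebra on classes $w_i\in E_2^{2,2p^i}$, for $i\geqslant1$. The class $w\coloneqq w_2$ is represented by
\begin{equation}\label{eq:w}
\sum_{i=1}^{p-1}\frac1p\binom pi x_1^{pi}x_2^{p(p-i)}.
\end{equation}
By Cartan's computation \cite{Cartan}, $H^*(K(\Z,3))$ is free graded commutative on generators of the same total degrees, so this spectral sequence degenerates. Up to sign, $\bar y$ is the Bockstein of $P^pP^1\iota$, which is Cartan's generator of degree $2p^2+2$. The decomposable classes of this degree have filtration at least $3$. Hence $\bar y$ is represented by a non-zero multiple of $w$.

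Multiplication by $v^j$ defines a map of cohomology theories $H^*\to E^{*-2j(p-1)}$, which sends $\bar z$ to the image of $v^jz$. So the class in the statement has filtration at least $2\nu$ in \eqref{eq:ss}, and is represented there by a non-zero multiple of $v^jw^\nu\in E_2^{2\nu,*}$. The proposition follows from the next two claims.

\begin{claim}
The class $v^jw^\nu$ is non-zero in $E_2^{2\nu,*}$.
\end{claim}

\begin{proof}
Modulo $(c_1,\dots,c_n)$ we have $c_i(V\otimes L)=\binom ni c_1(L)^i$, and $\binom ni=0$ in $R$ for $0<i<n$. Also, the $n$th power of the formal sum of $x_1$ and $x_2$ lies in $(x_1^n,x_2^n)$. Thus the ideals $(c_1,\dots,c_n,x_1^n,\dots,x_s^n)$ are preserved by the coface maps. The quotient of $E_1$ by these ideals is the cobar complex of the finite free Hopf algebra $\mathcal A=R[x]/(x^n)$ with coefficients in the comodule $M=R[u]$. Its cohomology is $\on{Ext}_{\mathcal A^*}(R,M)$, where $\mathcal A^*$ is the dual algebra. The coaction sends $u$ to the formal sum of $u$ and $[p](x)=vx^p$, so it is trivial modulo $v$.

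Let $b\in\mathcal A^*$ be the functional which extracts the coefficient of $x^p$. In $h_*(BU(1))$ one has $b^p=v^pb$ \cite[Theorem 5.6]{RW}. So $b^p=0$ in $\mathcal A^*$, and we may restrict along the map of augmented algebras $\mathcal B=R[b]/(b^p)\to\mathcal A^*$. Since $bM\subset vM$ and $v^{p-1}=0$, we have $b^{p-1}M=0$. The periodic resolution of $R$ over $\mathcal B$ gives
\[\on{Ext}_{\mathcal B}^{2\nu}(R,\F_p)=\F_p,\qquad \on{Ext}_{\mathcal B}^{2\nu}(R,M)=\on{Ker}(b|_M)/b^{p-1}M\subset M.\]
Hence the module map $\F_p\to M$, $1\mapsto v^j$, is injective on $\on{Ext}^{2\nu}_{\mathcal B}(R,-)$. It sends the restriction of $w^\nu$ to that of $v^jw^\nu$.

It remains to see that $w^\nu$ is non-zero in $\on{Ext}_{\mathcal B}(R,\F_p)=\on{Ext}_{\F_p[b]/(b^p)}(\F_p,\F_p)$. Modulo $v$, and for $i<p$, the functional $b^i$ is $i!$ times the coefficient of $x^{pi}$. So the cocycle \eqref{eq:w} takes the value $(p-1)!=-1$ on $(b^i,b^{i'})$ if $i+i'=p$, and the value $0$ otherwise. This is the standard polynomial generator of $\on{Ext}_{\F_p[b]/(b^p)}(\F_p,\F_p)$, up to sign.
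\end{proof}

\begin{claim}
In \eqref{eq:ss} we have $d_r=0$ for $2\leqslant r\leqslant2p-2$. In particular, no non-zero element of $E_2^{2\nu,*}$ is hit by a differential.
\end{claim}

\begin{proof}
Let $\ell>n$ be a prime which is a primitive root modulo $p$. Since $\ell$ is prime to the order of the Weyl group, there is an unstable Adams operation $\psi\colon B\mathcal G\to B\mathcal G$ which extends, up to homotopy, the map induced by the $\ell$th power on a maximal torus \cite{Wilkerson,JMO}. It acts by $\ell^i$ on $H^{2i}(B\mathcal G,\Q)$. It acts by $\ell$ on $H_2(B\mathcal G,\Z)=\pi_1(\mathcal G)$, which is a quotient of the fundamental group of the torus. As $\alpha$ is torsion, the universal coefficient theorem gives $\psi^*\alpha=\ell\alpha$.

Therefore $\psi$ lifts to a self-map of the fibration $X_0\to B\mathcal G$, of degree $\ell$ on the fiber $BU(1)$. This induces a self-map of the simplicial space $X_\bullet$, and so of \eqref{eq:ss}.

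By the Serre spectral sequence of $X_s\to B\mathcal G$, the operator $\psi^*-\ell^i$ is nilpotent on $H^{2i}(X_s,\Q)$. Since $H^*(X_s,\Z)$ is torsion-free, it is nilpotent on $H^{2i}(X_s)$ as well. The group $E^{2i}(X_s)$ has a natural finite filtration with quotients $H^{2i+2a(p-1)}(X_s)$, and $\ell^{p-1}=1$ in $\F_p$. Hence $\ell^i$ is the only eigenvalue of $\psi^*$ on $E_r^{s,2i}$. The odd rows vanish, and $d_r\colon E_r^{s,t}\to E_r^{s+r,t-r+1}$ commutes with $\psi^*$. So $d_r=0$ unless $2(p-1)$ divides $r-1$.

Finally, a differential landing in column $2\nu$ has $r\leqslant2\nu\leqslant2p-2$.
\end{proof}

This completes the proof of Proposition~\ref{prop:generic}.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

Suppose that $\alpha_{n,m}$ is split by a torsor under a $g$-dimensional abelian variety over a prime-to-$p$ extension $F'$ of $F_{n,m}$. This property persists when $F_{n,m}$ is replaced by a larger field, because the tensor product of that field with $F'$ has a factor of degree prime to $p$. All the data are defined over a finitely generated subfield of $k$. Embedding this subfield in $\CC$, we may assume that $k=\CC$.

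Put $j=324g^4$ and $\nu=44g^4(j+1)$. Then $j<\nu\leqslant14300g^8<p$. Let $E=h/v^{j+1}$.

Recall that $F_{n,m}=\CC(V)^{\bG}$, where $\bG=\mathrm{GL}_n/\mu_m$. By \cite[Remark 1.4]{Totaro}, there is an open subset $U$ of a representation of $\bG$, with complement of arbitrarily large codimension, which is a $\bG$-torsor over a quasi-projective variety. Let $X=(V\times U)/\bG$. This is a smooth connected quasi-projective variety. It carries an Azumaya algebra whose class over $\CC(X)$ is the pullback of $\alpha_{n,m}$. Let $\alpha\in\Br(X)$ be the $p$-primary component of the class of this algebra. Being a multiple of that class, $\alpha$ satisfies the hypothesis of Proposition~\ref{prop:obstruction}. By \eqref{eq:defect}, we get
\[v^jy(\alpha)^\nu\in v^{j+1}h^*(X).\]
So $v^jy(\alpha)^\nu$ vanishes in $E^*(X)$.

The topological class of $\alpha$ is pulled back from the $p$-primary component of the universal class in $H^3(B\bG,\Z)$. We may choose $U$ so that $X\to B\bG$ is as highly connected as we like. Since $E$ has finitely many non-zero homotopy groups, the same vanishing then holds in $E^*(B\bG)$. Now pull back along the block diagonal homomorphism $U(p^2)/\mu_p\to\mathrm{GL}_n(\CC)/\mu_m$, which exists because $p^2\mid n$ and $p\mid m$. The universal class, and hence its $p$-primary component, pulls back to the class considered in Section~\ref{sec:generic}. This contradicts Proposition~\ref{prop:generic}.\qed

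\begin{rmk}\label{rmk:upper}
The method of $\mu_n$-isogenies from \cite{AA} shows that no lower bound can be more than polynomial in the index. Let $\alpha\in H^2(F,\mu_n)$ have index $n$, where $F$ has characteristic zero. Choose a finite splitting field $L$ of $\alpha$ and an elliptic curve $C$ over $L$ containing $\mu_n$. One can take $[L:F]=n$ if $F\supset\overline\Q$, and $[L:F]\leqslant n^3$ in general. The Weil restriction $A=R_{L/F}(C)$ contains $\mu_n$, and $\alpha$ maps to zero in $H^2(F,A)=H^2(L,C)$. Hence $\alpha$ is the coboundary of a torsor $T$ under $A/\mu_n$. This torsor has dimension $[L:F]$, and it splits $\alpha$ because it becomes trivial over $F(T)$.
\end{rmk}

\end{document}
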